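\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\mathbf e}

\title{Spontaneous breaking of translation invariance\\ in continuum Widom--Rowlinson models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two species of particles in $\mathbb R^d$ which repel each other through a radial pair potential. For the hard-core potential of Widom and Rowlinson, we prove that when $d\geq4$ and the activity is large, some Gibbs state is not translation invariant. When $d=3$, we prove the same for the integrable potentials $(1+r)^{-s}$ with $3<s<4$. These states contain a flat interface of arbitrary position and orientation. To our knowledge, they are the first examples of broken translation invariance in a continuum particle system with an integrable pair interaction. The main tool is an infrared bound along the interface. It is obtained without reflection positivity, by bounding reflected differences like those studied by Duminil-Copin and Panis.
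\end{abstract}

\section{Introduction}

The Widom--Rowlinson models \cite{WR} describe a mixture of two gases, labelled $+$ and $-$, in which only unlike particles interact. A configuration is a pair $\omega=(\omega^+,\omega^-)$ of locally finite subsets of $\mathbb R^d$. Fix a potential $\phi:[0,\infty)\to[0,\infty]$ and an \emph{activity} $z>0$. In a bounded set $\Lambda$, the free measure $\mu_\Lambda$ is the law of two independent Poisson processes of intensity $z$, weighted by
\begin{equation}
W(\omega):=\prod_{x\in\omega^+,\;y\in\omega^-}e^{-\phi(|x-y|)},
\end{equation}
where $|\cdot|$ is the Euclidean norm. We treat two cases:
\begin{itemize}
\item[(H)] the original \emph{hard-core} model, with $\phi(r)=\infty$ for $r\leq1$ and $\phi(r)=0$ for $r>1$, in dimension $d\geq4$;
\item[(P)] the \emph{power-law} model, with $\phi(r)=(1+r)^{-s}$ and $3<s<4$, in dimension $d=3$.
\end{itemize}

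Set $f:=1-e^{-\phi}$ and $u_x(\xi):=\prod_{y\in\xi}e^{-\phi(|x-y|)}$. A \emph{Gibbs state} is a solution of the Dobrushin--Lanford--Ruelle equations. Equivalently \cite{NZ}, it is a probability measure $\mu$ such that, for both signs and all measurable $\Phi\geq0$,
\begin{equation}\label{eq:GNZ}
\mu\Big[\sum_{x\in\omega^\pm}\Phi(x,\omega\setminus x)\Big]=z\int_{\mathbb R^d}\mu\big[u_x(\omega^\mp)\Phi(x,\omega)\big]\,\mathrm dx.
\end{equation}
By Mecke's theorem \cite{LP}, this says that given $\omega^\mp$, the process $\omega^\pm$ is Poisson with intensity $z\,u_x(\omega^\mp)\mathrm dx$. Ruelle \cite{Rue} proved that the hard-core model has two distinct translation-invariant Gibbs states when $d\geq 2$ and $z$ is large. Percolation proofs were given in \cite{CCK,GLM}.

The interaction is invariant under all isometries of $\mathbb R^d$. It is a long-standing problem to show that a continuum particle system can break this symmetry in equilibrium. Its best known form is the crystal problem; see \cite{BL,Der} for background.

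When $d=1$, translation invariance is broken in the Coulomb gas with a neutralising background \cite{Kun,AGL}, whose potential grows with the distance. When $d=2$, it cannot be broken for a large class of potentials \cite{FP}, which includes the hard-core Widom--Rowlinson model \cite{Ric}. When $d\geq3$, positional order has been proved in models of solids built on a reference lattice, see for instance \cite{GT}. We know of no such result for a Gibbs point process with an integrable pair interaction (meaning that $f$ is integrable on $\mathbb R^d$).

On a lattice, translation invariance can be broken by an interface between two phases. For the Ising model in $d\geq3$ this was shown at low temperature by Dobrushin \cite{Dob} and van Beijeren \cite{vB}. Jiang and Lang \cite{JL} recently reached all temperatures below the critical one when $d\geq4$. For a fluid, capillary wave theory \cite{BLS} predicts that an interface stays localised when $d\geq4$. Two usual tools are however missing. The interface can be moved by an arbitrarily small amount at no cost, so there is no rigid configuration to expand around as in \cite{Dob}. Moreover, the infrared bound of \cite{FSS}, the standard tool for continuous symmetries, requires reflection positivity, which is not available here.

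In this paper, we prove that translation invariance is broken at large activity in both cases (H) and (P); see Theorems \ref{thm:H} and \ref{thm:P}. Our states are interface states and not crystals. The case of short-range interactions in $\mathbb R^3$ remains open.

\subsection{The main theorem: an infrared bound along a hyperplane}

We call $x_d$ the \emph{height} of $x$, and the first $d-1$ directions \emph{horizontal}. A function of $\omega$ is \emph{increasing} if it increases with $\omega^+$ and decreases with $\omega^-$. The following observables measure the absence of one species near a point.

\begin{Def}[Probes]
Let $g:=\mathbf 1_{[0,1/10]}$ in case (H), and $g:=1-e^{-16\phi}$ in case (P). For a point $x$ and a finite set $B$, define
\begin{equation}
F^\pm_x:=\prod_{a\in\omega^\pm}\big(1-g(|a-x|)\big),\qquad F^\pm(B):=\frac1{|B|}\sum_{x\in B}F_x^\pm .
\end{equation}
Set $\ell:=3/2$ and $B_n:=\{0,\ell,\dots,(n-1)\ell\}^{d-1}\times\{0\}$.
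\end{Def}

In case (H), $F_x^\pm$ is the indicator that $\omega^\pm$ misses the ball $Q_x$ of centre $x$ and radius $1/10$. In case (P), $F_x^\pm=u_x(\omega^\pm)^{16}$. The exponent is chosen larger than $2^s$, so that for $|x-y|\leq1$ and every $a$,
\begin{equation}\label{eq:slow}
\phi(|a-y|)\leq16\,\phi(|a-x|),\qquad u_y(\omega^\pm)\geq F_x^\pm .
\end{equation}

\begin{Thm}\label{thm:main}
Assume \textup{(H)} or \textup{(P)}. For every $z>0$, there exists a Gibbs state $\mu$ with the following properties.
\begin{enumerate}
\item[$(i)$] It is invariant under horizontal translations, and under the reflection $x_d\mapsto-x_d$ combined with the exchange of the two species.
\item[$(ii)$] If $\Phi$ is bounded, local and increasing, then $t\mapsto\mu[\Phi(\omega-t\e_d)]$ is non-decreasing.
\item[$(iii)$] If $n$ is a power of two, then
\begin{equation}\label{eq:main}
\Var_\mu\big(F^+(B_n)\big)\leq
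\begin{cases}
C(d,z)\,n^{3-d}&\text{in case \textup{(H)},}\\
C(s)\,z^{-1}n^{s-4}&\text{in case \textup{(P)}.}
\end{cases}
\end{equation}
\end{enumerate}
\end{Thm}

The proof of \eqref{eq:main} works with reflected differences, as do Duminil-Copin and Panis \cite{DP}. They fold a random current of the Ising model along the hyperplane of a reflection $\cR$, and reveal the symmetric set $\mathcal G$ of vertices that are not connected to this hyperplane. For $x$ on the same side as $0$, this gives
\begin{equation}\label{eq:DP}
\langle\sigma_0\sigma_x\rangle-\langle\sigma_0\sigma_{\cR x}\rangle=\mathbf E\big[\mathbf 1_{0,x\in\mathcal G}\langle\sigma_0\sigma_x\rangle_{\mathcal G}\big];
\end{equation}
see the proof of \cite[Lemma 2.5]{DP}. In words, once suitable symmetric information is revealed, a reflected difference becomes an average of correlations in a random system which still obeys correlation inequalities. Only the symmetry of the model under $\cR$ is needed, and not reflection positivity.

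We have no currents, and we condition on a symmetric noisy measurement of the probes. If the measurement is weak enough, the conditioned gas still satisfies the FKG inequality. This gives Lemma \ref{lem:reflection}, a one-sided analogue of \eqref{eq:DP}. In \cite{DP}, the correlations of the random system are then bounded from below. Here we bound them from above, using that the measurement itself predicts the probes.

Two further ingredients come from elsewhere. Conditioning on an auxiliary field is in the spirit of the Hubbard--Stratonovich transformation, as used for instance in \cite{BB}. To fix the mean position of the interface, we combine a form of the sum rule of Lovett, Mou and Buff \cite{LMB} and Wertheim \cite{Wer} with a covariance comparison of Newman \cite{New}.

By $(i)$ and \eqref{eq:GNZ}, the densities of the two species under $\mu$ depend only on the height $t$. They are the continuous functions $\rho^\pm(t):=z\mu[u_{t\e_d}(\omega^\mp)]$, and $\rho^-(t)=\rho^+(-t)$. Property $(ii)$ extends by truncation to integrable functions such as particle counts, so $\rho^+$ is non-decreasing.

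\begin{Lem}\label{lem:constant}
If $\rho^+$ is constant, then $\mu$ is invariant under all translations.
\end{Lem}

\begin{proof}
Let $\Phi$ take values in $[0,1]$ and depend only on a bounded set $\Lambda$. Put $N:=|\omega^+\cap\Lambda|-|\omega^-\cap\Lambda|$. Both $N+\Phi$ and $N-\Phi$ are increasing, and vertical translations do not change the expectation of $N$. By $(ii)$, they do not change that of $\Phi$ either.
\end{proof}

\subsection{Applications}

By $(i)$ and $(iii)$, the two species are present in equal proportions along the hyperplane $\{x_d=0\}$. At large activity this cannot happen in a translation-invariant state, as we now show.

\paragraph{Symmetry breaking for the hard-core model.}

\begin{Thm}\label{thm:H}
Let $d\geq4$. There exists $z_0(d)$ such that for all $z\geq z_0(d)$, the hard-core Widom--Rowlinson model on $\mathbb R^d$ has a Gibbs state in which the density of $+$ particles is a non-constant monotone function of $x_d$. This state is not invariant under any translation by a vector $v$ with $v_d\neq0$.
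\end{Thm}

\begin{proof}
Let $\mu$ be given by Theorem \ref{thm:main}. By Lemma \ref{lem:constant}, it suffices to rule out that $\mu$ is translation invariant. Suppose that it is, and set $\sigma_x:=F_x^--F_x^+$. We claim that for $z\geq z_0(d)$,
\begin{equation}\label{eq:LRO}
\mu[\sigma_0\sigma_x]\geq0.96\qquad\text{for all }x\in\mathbb R^d.
\end{equation}
This is a contradiction. Indeed, $F^+(B_n)$ and $F^-(B_n)$ have the same law by $(i)$, so $(iii)$ implies that the average of $\sigma$ over $B_n$ tends to $0$ in $L^2(\mu)$.

To prove the claim, we use the random-cluster representation of \cite{CCK,GLM}. Join any two particles at distance at most $1$. Under $\mu_\Lambda$, the union $\omega^+\cup\omega^-$ is a Poisson process of intensity $z$ weighted by $2^k$, where $k$ is the number of clusters. Adding a point lowers $k$ by at most $3^d$. Hence the union stochastically dominates a Poisson process $\Pi$ of intensity $2^{-3^d}z$ in $\Lambda$, see \cite{CCK,GK}.

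Let $E_{x,r}$ be the event that a particle of $Q_0$ is connected to a particle of $Q_x$ inside the ball of centre $0$ and radius $r$. Tile space with cubes of diameter $1/10$. The cubes hit by $\Pi$ form a Bernoulli site percolation whose parameter tends to $1$ as $z\to\infty$. So for $z\geq z_0(d)$ and every $x$, we can fix $r$ such that $\mathbb P[\Pi\in E_{x,r}]\geq0.99$.

For a large box $\Lambda$, consider the integer translates of $E_{x,r}$ that are supported in $\Lambda$. Let $\mathcal A_\Lambda$ be the event that fewer than $98\%$ of them occur. For $\Pi$, these translates have a finite range of dependence, so $\mathcal A_\Lambda$ has probability at most $e^{-c|\Lambda|}$, with $c>0$ independent of $\Lambda$. By domination, $\mu_\Lambda[\mathcal A_\Lambda]\leq e^{-c|\Lambda|}$.

Let $S$ be the set of points outside $\Lambda$ at distance at most $1$ from it. Under $\mu$, given the configuration outside $S$, the set $S$ is empty with probability at least $e^{-2z|S|}$. When it is empty, the configuration in $\Lambda$ has law $\mu_\Lambda$. Therefore
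\[
\mu[\mathcal A_\Lambda]\leq e^{2z|S|}\mu_\Lambda[\mathcal A_\Lambda]\longrightarrow0\qquad\text{as }\Lambda\nearrow\mathbb R^d.
\]
Translation invariance now gives $\mu[E_{x,r}]\geq0.98$. On $E_{x,r}$, both $Q_0$ and $Q_x$ are occupied and all their particles belong to the same species, so $\sigma_0\sigma_x=1$. This proves \eqref{eq:LRO}.
\end{proof}

\paragraph{Symmetry breaking in three dimensions.}

\begin{Thm}\label{thm:P}
Let $3<s<4$. There exists $z_0(s)$ such that for all $z\geq z_0(s)$, the conclusion of Theorem \ref{thm:H} holds for the model on $\mathbb R^3$ with potential $(1+r)^{-s}$.
\end{Thm}

\begin{proof}
Suppose again that the state $\mu$ of Theorem \ref{thm:main} is translation invariant. Then both species have the same density $\rho$. Set $m:=\mu[F_0^+]=\mu[F_0^-]$.

We first bound $m$ from below. Condition on the configuration outside a box $\Lambda$. Let $Z(\theta)$ be the grand-canonical partition function in $\Lambda$, with this boundary condition and with activity $e^\theta z$. Keeping only configurations without $-$ particles gives $\log Z(0)\geq z\int_\Lambda u_x(\omega^-\setminus\Lambda)\mathrm dx$. Dropping all interactions gives $\log Z(-1)\leq2z|\Lambda|/e$. Since $\log Z$ is convex, the conditional mean number of particles in $\Lambda$ is at least $\log Z(0)-\log Z(-1)$. Moreover,
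\[
\mu[u_x(\omega^-\setminus\Lambda)]\geq1-z\int_{\Lambda^c}\phi(|x-y|)\,\mathrm dy.
\]
As $\phi$ is integrable on $\mathbb R^3$, letting $\Lambda\nearrow\mathbb R^3$ yields $2\rho\geq(1-2/e)z\geq z/4$. Hence $\mu[u_0(\omega^+)]\geq1/8$, and $m\geq8^{-16}$ by Jensen's inequality.

On the other hand, $g\geq1/2$ on $[0,1]$, so \eqref{eq:slow} gives
\[
\mu[F_0^-\mid\omega^+]=\exp\Big(-z\int g(|y|)\,u_y(\omega^+)\,\mathrm dy\Big)\leq e^{-zF_0^+}.
\]
Take expectations, and use Chebyshev's inequality together with \eqref{eq:main} for $n=1$:
\[
m\leq e^{-zm/2}+\frac{4C(s)}{zm^2}.
\]
For large $z$, this contradicts $m\geq8^{-16}$.
\end{proof}

\paragraph{The set of Gibbs states.} Applying isometries to $\mu$ gives an interface state for every oriented hyperplane. In particular, rotation invariance is broken too.

\begin{Cor}
Under the assumptions of Theorem \ref{thm:H} or \ref{thm:P}, there are uncountably many extremal Gibbs states.
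\end{Cor}

\begin{proof}
The state $\mu$ is a mixture of extremal Gibbs states \cite{Pre}, so one of these, say $\nu$, is not invariant under all vertical translations. Those which preserve $\nu$ form a closed proper subgroup of $\mathbb R$, which is therefore countable. Hence $\nu$ has uncountably many distinct translates, and all are extremal.
\end{proof}

\begin{Rem}
In case (H), $\omega^+$ alone is a Gibbs process for the one-component penetrable sphere (or area-interaction) model \cite{WR}. Theorem \ref{thm:H} thus also provides a localised liquid--vapour interface, without gravity, for that model.
\end{Rem}

\section{Proof of Theorem \ref{thm:main} for the hard-core model}

We construct $\mu$ as a limit of measures on cylinders with a weak vertical field. Everything in this section applies to both models, except Lemma \ref{lem:weak} and Proposition \ref{prop:IRH}.

\subsection{Correlation inequalities on a cylinder}

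Let $L=2^k\ell$ with $k\geq3$, and let $\mathbb C_L:=(\mathbb R/L\mathbb Z)^{d-1}\times\mathbb R$. On $\mathbb C_L$, we define $W$, $u_x$ and the probes using the distance of the cylinder, still written $|x-y|$. We abbreviate $F^+$ to $F$, and $f(|x-y|)$ to $f(x-y)$, and likewise for $g$ and $\phi$.

Let $z^+,z^-\geq0$ be bounded functions on $\mathbb C_L$ such that $z^+$ vanishes below some height and $z^-$ vanishes above some height. The \emph{measure with activities $(z^+,z^-)$} is the law of two independent Poisson processes with these intensities, weighted by $W$. This weight has positive expectation. In case (H), $W=1$ as soon as a long enough section of the cylinder is empty. In case (P), the energy $-\log W$ has finite mean because $s>2$. Given one species, the other is Poisson with intensity $z^\pm(x)u_x(\omega^\mp)\mathrm dx$.

A measure is \emph{associated} if any two increasing square-integrable functions have non-negative covariance. Poisson processes are associated \cite{LP}. The formula
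\begin{equation}\label{eq:totalcov}
\Cov(X,Y)=\mathbb E[\Cov(X,Y\mid\xi)]+\Cov\big(\mathbb E[X\mid\xi],\mathbb E[Y\mid\xi]\big)
\end{equation}
shows that $\omega$ is associated whenever $\xi$ is associated, and the law of $\omega$ given $\xi$ is associated and stochastically increasing in $\xi$. Write $\Delta_ah(\xi):=h(\xi\cup\{a\})-h(\xi)$.

\begin{Lem}[FKG inequality \cite{GK}]\label{lem:FKG}
Let $P$ be the law of a Poisson process of bounded intensity on $\mathbb C_L$. Let $h\geq0$ be bounded and positive on finite configurations, with $P[h]>0$ and $h(\xi)=\lim_{M\to\infty}h(\xi\cap\{|x_d|\leq M\})$. If $\Delta_a\Delta_b\log h(\xi)\geq0$ for all finite $\xi$ and all distinct $a,b\notin\xi$, then $P$ weighted by $h$ is associated.
\end{Lem}

\begin{proof}
The hypothesis says that $h(\xi\cup\{a\})/h(\xi)$ increases with $\xi$. For a finite intensity measure, this is the criterion of \cite{GK}. In general, weighting $P$ by $h(\xi\cap\{|x_d|\leq M\})$ gives a product of two associated measures, which is associated by \eqref{eq:totalcov}. These measures converge in total variation as $M\to\infty$.
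\end{proof}

The next statement goes back to Lebowitz and Monroe \cite{LM}.

\begin{Lem}\label{lem:mono}
The measure with activities $(z^+,z^-)$ is associated. It increases stochastically if $z^+$ is raised, or $z^-$ is lowered, on a bounded set.
\end{Lem}

\begin{proof}
The law of $\omega^+$ is a Poisson law weighted by $h(\xi):=\exp\big(-\int z^-(y)(1-u_y(\xi))\mathrm dy\big)$, and
\begin{equation}\label{eq:second}
\Delta_a\Delta_b\log h(\xi)=\int z^-(y)f(a-y)f(b-y)u_y(\xi)\,\mathrm dy\geq0.
\end{equation}
So $\omega^+$ is associated. Given $\omega^+$, the process $\omega^-$ is Poisson with an intensity that decreases with $\omega^+$. The first claim follows from \eqref{eq:totalcov}. Lowering $z^+$ to $\tilde z^+$ amounts to weighting the measure by the decreasing function $\prod_{x\in\omega^+}\tilde z^+(x)/z^+(x)$. Similarly, lowering $z^-$ amounts to weighting it by an increasing function. So the second claim follows from the first.
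\end{proof}

From now on, $\mu_L$ is the measure with activities
\begin{equation}\label{eq:gravity}
z^\pm(x):=z\,\alpha(\pm x_d/L),\qquad\alpha(t):=\max\{0,\min\{2,1+t\}\}.
\end{equation}
These activities are at most $2z$ everywhere, and at least $z/2$ when $|x_d|\leq1$. The measure $\mu_L$ has the symmetries listed in $(i)$. It is also invariant under every \emph{horizontal reflection} $x_i\mapsto c-x_i$, where $i<d$. Under $\mu_L$, the configuration $\omega-t\e_d$ has activities $z^\pm(\cdot+t\e_d)$, so $\mu_L$ satisfies $(ii)$ by Lemma \ref{lem:mono}.

\subsection{Reflected differences}

A \emph{measurement} is a random variable $\psi$ with finitely many values, drawn from a law that depends on $\omega^+$. Let $\cR$ be a horizontal reflection. We call $\psi$ \emph{symmetric} if this law is the same for $\omega^+$ and $\cR\omega^+$. We call it \emph{weak} if the conditional law of $\omega^+$, given any value of $\psi$, is associated. Below, $\omega$ has law $\mu_L$ and $\mathbb E$ averages over both $\omega$ and $\psi$.

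\begin{Lem}[Reflection lemma]\label{lem:reflection}
Let $\psi$ be a weak symmetric measurement, and let $X$ be a bounded decreasing function of $\omega^+$. Then
\begin{equation}
\mathbb E\big[(X-X\circ\cR)^2\big]\leq2\,\mathbb E\big[\Var(X\mid\psi)\big]\leq\mathbb E\big[\Var(X+X\circ\cR\mid\psi)\big].
\end{equation}
\end{Lem}

\begin{proof}
The pairs $(\omega,\psi)$ and $(\cR\omega,\psi)$ have the same law. Hence $X$ and $X\circ\cR$ have the same conditional mean and variance given $\psi$, and
\begin{align*}
\mathbb E\big[(X-X\circ\cR)^2\mid\psi\big]&=2\Var(X\mid\psi)-2\Cov(X,X\circ\cR\mid\psi),\\
\Var(X+X\circ\cR\mid\psi)&=2\Var(X\mid\psi)+2\Cov(X,X\circ\cR\mid\psi).
\end{align*}
The covariance is non-negative since $\psi$ is weak.
\end{proof}

We will combine this lemma with the elementary bound
\begin{equation}\label{eq:estimator}
\mathbb E[\Var(Y\mid\psi)]\leq\mathbb E[(Y-\widehat Y)^2],
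\end{equation}
valid for every function $\widehat Y$ of $\psi$. The task is thus to find weak measurements which are informative. Let $\Gamma:=(\ell\mathbb Z/L\mathbb Z)^{d-1}\times\{0\}$.

\begin{Lem}\label{lem:weak}
Assume \textup{(H)}. There exists $\varepsilon=\varepsilon(d,z)\in(0,1/16]$ with the following property. Let $i<d$ and $S\subset\Gamma\cap\{x_i=0\}$. Let $\cR$ be either $x_i\mapsto-x_i$ or $x_i\mapsto\ell-x_i$. Given $\omega$, let $(\psi_x)_{x\in S}$ be independent Bernoulli variables with means $\frac12+\varepsilon(F_x+F_{\cR x})$. Then $\psi$ is symmetric and weak.
\end{Lem}

\begin{proof}
Symmetry is clear. Call the balls $Q_x$ with $x\in S\cup\cR S$ \emph{cells}. Let $U$ be their union and let $\xi:=\omega^+\cap U$. Given $\xi$, the remaining particles have law $\mu^\xi$, the measure with activities $(z^+\mathbf 1_{U^c},\,z^-u_\cdot(\xi))$. By Lemma \ref{lem:mono}, $\mu^\xi$ is associated and increases with $\xi$. The law of $\psi$ depends on $\xi$ only. By \eqref{eq:totalcov}, it therefore suffices to prove that $\xi$ is associated given $\psi$.

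The law of $\xi$ is a Poisson law on $U$ weighted by a bounded positive function $Z$, obtained by integrating $W$ over the remaining particles. Writing $u_a=u_a(\omega^-)$, we have for $a,b\in U$,
\begin{equation}\label{eq:Z}
\Delta_a\Delta_b\log Z(\xi)=\log\frac{\mu^\xi[u_au_b]}{\mu^\xi[u_a]\,\mu^\xi[u_b]}\geq0.
\end{equation}
Call $(a,b)$ \emph{relevant} for $\xi$ if both points lie in $Q_x\cup Q_{\cR x}$ for the same $x\in S$, and each lies in a cell that $\xi$ does not meet. We claim that for relevant pairs,
\begin{equation}\label{eq:strict}
\Delta_a\Delta_b\log Z(\xi)\geq\kappa:=e^{-2zv_2}\big(1-e^{-zv_{1/10}/2}\big),
\end{equation}
where $v_r$ is the volume of a ball of radius $r$.

If $a$ and $b$ lie in the same cell, let $K$ be that cell. Otherwise $|x-\cR x|=3/2$, and we let $K$ be the ball of radius $1/10$ centred midway between $x$ and $\cR x$. In both cases, every point of $K$ is within distance $0.95$ of $a$ and of $b$. Also, $K$ is at distance at least $1.3$ from every cell containing neither $a$ nor $b$, and hence from $\xi$.

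Let $\mathcal E$ be the event that $\omega^-\cap K=\emptyset$. Both $u_a$ and $u_b$ vanish outside $\mathcal E$. Conditioning on $\mathcal E$ just sets the activity of $-$ particles to zero on $K$, so it preserves association. Therefore
\[
\mu^\xi[u_au_b]\geq\mu^\xi[\mathcal E]\,\mu^\xi[u_a\mid\mathcal E]\,\mu^\xi[u_b\mid\mathcal E]=\frac{\mu^\xi[u_a]\,\mu^\xi[u_b]}{\mu^\xi[\mathcal E]}.
\]
The $+$ particles outside $U$ are dominated by a Poisson process of intensity $2z$. So with probability at least $e^{-2zv_2}$, no $+$ particle is within distance $1$ of $K$. Given such an $\omega^+$, the number of $-$ particles in $K$ is Poisson with mean at least $zv_{1/10}/2$. Hence $\mu^\xi[\mathcal E]\leq1-\kappa$, which gives \eqref{eq:strict}.

Take $\varepsilon:=\kappa/16$. Conditioning on $\psi$ multiplies $Z$ by $\prod_{x\in S}\lambda_x$, where
\[
\lambda_x:=\tfrac12+(2\psi_x-1)\,\varepsilon\,(F_x+F_{\cR x}).
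\]
Adding a point can change $\lambda_x$ only if the point falls in an empty cell among $Q_x$ and $Q_{\cR x}$. So if $(a,b)$ is not relevant, then $\Delta_a\Delta_b\log\lambda_x(\xi)=0$ for every $x$. If $(a,b)$ is relevant, at most one of these second differences is non-zero. It is at least $-16\varepsilon=-\kappa$, because $\log\lambda_x$ takes its values in an interval of length at most $8\varepsilon$. By \eqref{eq:Z} and \eqref{eq:strict}, Lemma \ref{lem:FKG} applies to $Z\prod_x\lambda_x$.
\end{proof}

Let $n$ be a power of two with $2n\ell\leq L$. An \emph{$n$-block in direction $i$} is a rectangle $B\subset\Gamma$ with $n$ points along direction $i$, and $n$ or $2n$ points along each other horizontal direction. We write $B':=B+n\ell\e_i$ for the adjacent block.

\begin{Prop}[Infrared bound]\label{prop:IRH}
Assume \textup{(H)}. For every $n$-block $B$,
\begin{equation}
\mu_L\big[(F(B)-F(B'))^2\big]\leq\varepsilon^{-2}n^{3-d}.
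\end{equation}
\end{Prop}

\begin{proof}
After a translation, $B=\bigcup_{0\leq j<n}(S+j\ell\e_i)$, where $S\subset\Gamma\cap\{x_i=0\}$ and $|S|\geq n^{d-2}$. Set
\[
X_j:=F(S+j\ell\e_i),\qquad V(j):=\mu_L[(X_j-X_0)^2],\qquad\delta:=\frac1{4\varepsilon^2|S|}.
\]
For the measurement of Lemma \ref{lem:weak}, define
\[
\widehat Y:=\frac1{\varepsilon|S|}\sum_{x\in S}\big(\psi_x-\tfrac12\big).
\]
Given $\omega$, this variable has mean $X_0+X_0\circ\cR$ and variance at most $\delta$.

First take $\cR:x_i\mapsto\ell-x_i$, so that $X_0\circ\cR=X_1$. Lemma \ref{lem:reflection} and \eqref{eq:estimator} give
\[
V(1)\leq\mathbb E[(X_0+X_1-\widehat Y)^2]\leq\delta.
\]
Next take $\cR:x_i\mapsto-x_i$. Then $X_j\circ\cR=X_{-j}$, and $\widehat Y/2$ has mean $X_0$ given $\omega$. The same two inequalities, with translation invariance, give
\[
V(2j)\leq2\,\mathbb E\big[(X_j-\widehat Y/2)^2\big]=2V(j)+2\,\mathbb E\big[(X_0-\widehat Y/2)^2\big]\leq2V(j)+\delta.
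\]
Thus $V(2j)+\delta\leq2(V(j)+\delta)$, and $V(n)\leq2\delta n$ since $n$ is a power of two. Finally, $F(B)-F(B')$ is the average of $X_j-X_{j+n}$ over $0\leq j<n$, so its second moment is at most $V(n)$.
\end{proof}

\subsection{Proof of the theorem}\label{sec:conclusion}

Proposition \ref{prop:IRH} says nothing about the global average $F(\Gamma)$. This one is controlled by the field in \eqref{eq:gravity}.

\begin{Lem}\label{lem:zero}
In both cases, $\Var_{\mu_L}(F(\Gamma))\to0$ as $L\to\infty$.
\end{Lem}

\begin{proof}
Fix $r\geq1$ and let $L\geq2r$. Let $F^r_x$ be defined like $F_x$, but with $g_r:=g\mathbf 1_{[0,r]}$ in place of $g$, and set $X:=F^r(\Gamma)$. Then $\mu_L[|X-F(\Gamma)|]\leq2z\int_{|y|>r}g(|y|)\mathrm dy$, which tends to $0$ as $r\to\infty$, uniformly in $L$. So it suffices to show that $\Var(X)\to0$ for fixed $r$. The constants below depend on $r$ and $z$ but not on $L$.

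Let $N$ be the number of $+$ particles with $|x_d|\leq L/2$. For $0<t\leq L/2$, \eqref{eq:gravity} gives
\[
z^+(x+t\e_d)\geq z^+(x)\Big(1+\frac t{2L}\mathbf 1_{|x_d|\leq L/2}\Big),\qquad z^-(x+t\e_d)\leq z^-(x).
\]
By Lemma \ref{lem:mono}, the law of $\omega-t\e_d$ therefore dominates $\mu_L$ weighted by $(1+\frac t{2L})^N$. As $X$ is decreasing, we get, as $t\downarrow0$,
\[
\mu_L[F^r_{t\e_d}]\leq\frac{\mu_L[X(1+\frac t{2L})^N]}{\mu_L[(1+\frac t{2L})^N]}=\mu_L[F_0^r]+\frac t{2L}\Cov(X,N)+o(t).
\]
On the other hand, $g_r$ is bounded, non-increasing and compactly supported, so
\[
\big|\mu_L[F^r_{t\e_d}]-\mu_L[F_0^r]\big|\leq2z\int\big|g_r(y-t\e_d)-g_r(y)\big|\,\mathrm dy\leq C_1t.
\]
Hence $-\Cov(X,N)\leq2C_1L$.

Adding a $+$ particle lowers $X$ by at most $C_2L^{1-d}$, and does so only if the particle is counted by $N$. So $X+C_2L^{1-d}N$ is increasing, and its covariance with $X$ is non-positive. Therefore
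\[
\Var(X)\leq-C_2L^{1-d}\Cov(X,N)\leq2C_1C_2L^{2-d}\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case \textup{(H)}]
We use only that for some $A,\gamma>0$, all $L$ and all $n$-blocks $B$,
\begin{equation}\label{eq:input}
\mu_L\big[(F(B)-F(B'))^2\big]\leq An^{-\gamma}.
\end{equation}
Proposition \ref{prop:IRH} gives this with $A=\varepsilon^{-2}$ and $\gamma=d-3$.

One passes from $B_n$ to $B_{2n}$ in $d-1$ steps, each of which replaces an $n$-block $B$ by $B\cup B'$. Each step changes the average of the probes by $\frac12(F(B')-F(B))$. Summing $L^2$ norms over the steps and over dyadic scales up to $\Gamma$, we obtain
\[
\|F(B_n)-F(\Gamma)\|_{L^2(\mu_L)}\leq C(d,\gamma)\sqrt A\,n^{-\gamma/2}.
\]
With Lemma \ref{lem:zero}, this yields
\begin{equation}\label{eq:limsup}
\limsup_{L\to\infty}\Var_{\mu_L}(F(B_n))\leq C(d,\gamma)^2A\,n^{-\gamma}.
\end{equation}

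Now identify $\mathbb C_L$ with $[-L/2,L/2)^{d-1}\times\mathbb R$. The marginal of $\mu_L$ on a bounded set $\Lambda$ has density at most $e^{4z|\Lambda|}$ with respect to two independent Poisson processes of intensity $2z$. By weak-$*$ compactness and a diagonal argument, there is a subsequence along which $\mu_L$ converges, on all bounded local functions, to a probability measure $\mu$.

Particle counts are uniformly integrable. Moreover, ignoring the particles at distance greater than $r$ from $x$ changes $u_x$ and $F_x$ in $L^1$ by at most $2z\int_{|y|>r}(f+g)(|y|)\mathrm dy$, under both $\mu_L$ and $\mu$. Each $\mu_L$ satisfies \eqref{eq:GNZ} on the cylinder, with $z^\pm(x)$ in place of $z$, and $z^\pm\to z$ locally uniformly. We may thus pass to the limit in \eqref{eq:GNZ} for bounded local $\Phi$ with bounded support in $x$. Such functions determine both sides, so $\mu$ is a Gibbs state. It inherits $(i)$ and $(ii)$ from $\mu_L$, and $(iii)$ follows from \eqref{eq:limsup}.
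\end{proof}

\section{Proof of Theorem \ref{thm:main} for the power-law model}

When $d=3$, a bound like that of Proposition \ref{prop:IRH} is no longer summable over scales. However, the tail of $\phi$ makes \eqref{eq:second} strictly positive even for distant points. This allows us to measure the average of a whole block at once. The constants in this section depend only on $s$.

\begin{Prop}\label{prop:IRP}
Assume \textup{(P)}. There exists $C>0$ such that for all $z>0$ and every $n$-block $B$,
\begin{equation}
\mu_L\big[(F(B)-F(B'))^2\big]\leq Cz^{-1}n^{s-4}.
\end{equation}
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:main} in case \textup{(P)}]
The proposition is \eqref{eq:input} with $A=C/z$ and $\gamma=4-s$, so the argument of Section \ref{sec:conclusion} applies unchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:IRP}]
Let $\cR$ be the horizontal reflection exchanging $B$ and $B'$. Set $T:=B\cup B'$ and $Y:=F(T)$. Note that $n^2\leq|T|\leq4n^2$ and that $T$ has diameter at most $5n$. Given $\omega$, let $\psi_1,\dots,\psi_k$ be independent Bernoulli variables with mean $\frac14+\frac12Y$. This measurement is symmetric. We determine how large $k$ can be while keeping it weak.

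Fix a finite configuration $\xi$ of $+$ particles and two further points $a,b$. Set
\[
\Sigma:=\sum_{x\in T}\phi(a-x)\phi(b-x)F_x(\xi).
\]
Restrict the integral in \eqref{eq:second} to the disjoint balls of radius $1/2$ centred on $T$. Using $f\geq\phi/2$ and \eqref{eq:slow}, we get
\begin{equation}\label{eq:gain}
\Delta_a\Delta_b\log h(\xi)\geq c_1z\,\Sigma.
\end{equation}

Conditioning on $\psi$ adds $k$ terms to $\log h$. Each has the form $\theta(Y)$, where $\theta(y)$ is $\log(\frac14+\frac y2)$ or $\log(\frac34-\frac y2)$. On $[0,1]$ we have $|\theta'|\leq2$ and $|\theta''|\leq4$. For $p,q\in[0,1]$, let
\[
Y(p,q):=\frac1{|T|}\sum_{x\in T}F_x(\xi)\big(1-p\,g(a-x)\big)\big(1-q\,g(b-x)\big)\in[0,1].
\]
Then $\Delta_a\Delta_b\,\theta(Y)$ is the integral of $\partial_p\partial_q\,\theta(Y(p,q))$ over the unit square. Since $g\leq16\phi$,
\begin{equation}\label{eq:loss}
|\Delta_a\Delta_b\,\theta(Y)|\leq\frac{C_1}{|T|}\,\Sigma+\frac{C_1}{|T|^2}\sum_{x\in T}\phi(a-x)F_x(\xi)\sum_{y\in T}\phi(b-y).
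\end{equation}

We claim that for every $x\in T$,
\begin{equation}\label{eq:tail}
\sum_{y\in T}\phi(b-y)\leq C_2n^s\phi(b-x).
\end{equation}
If $|b-x|\leq10n$, the left side is bounded by a constant because $s>2$, while $\phi(b-x)\geq(11n)^{-s}$. Otherwise $|b-y|\geq|b-x|/2$ for all $y\in T$, and the left side is at most $16|T|\phi(b-x)\leq64n^s\phi(b-x)$. This proves \eqref{eq:tail}.

By \eqref{eq:loss} and \eqref{eq:tail}, $|\Delta_a\Delta_b\,\theta(Y)|\leq C_3n^{s-4}\Sigma$. Comparing with \eqref{eq:gain} and applying Lemma \ref{lem:FKG}, we find that $\psi$ is weak for
\[
k:=\lfloor c_2\,z\,n^{4-s}\rfloor,\qquad c_2:=c_1/C_3.
\]
If $k=0$, the proposition is trivial with $C=8/c_2$, as its left side is at most $1$. If $k\geq1$, set $\widehat Y:=\frac2k\sum_{j}\psi_j-\frac12$. Given $\omega$, this variable has mean $Y$ and variance at most $1/k$. Since $F(B)+F(B)\circ\cR=2Y$, Lemma \ref{lem:reflection} and \eqref{eq:estimator} give
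\[
\mu_L\big[(F(B)-F(B'))^2\big]\leq4\,\mathbb E[(Y-\widehat Y)^2]\leq\frac4k\leq\frac8{c_2}\,z^{-1}n^{s-4}.\qedhere
\]
\end{proof}

\end{document}
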